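\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathscr F}
\newcommand{\Dom}{\mathcal O}
\newcommand{\Cub}{\mathscr D}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tb}{\bar\tau}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}

\title[Transport noise for supercritical wave equations]{Global classical solutions by transport noise for energy-supercritical wave equations}
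\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Regularization by noise, global well-posedness, defocusing wave equation, energy-supercritical equations, transport noise, scaling limit.}
\subjclass[2020]{Primary: 60H50, Secondary: 60H15, 35L71, 35B65}

\begin{abstract}
Global regularity for the energy-supercritical defocusing wave equation is a long-standing open problem in three dimensions, and it fails for complex-valued solutions in four dimensions. We show that it holds in both dimensions once the velocity is advected by a transport noise. The solution is almost surely global and smooth in space, for all smooth data of any size, all odd powers and every positive noise intensity. The noise conserves the energy pathwise, and it may even be constant in space. On the torus, we also identify the strongly damped wave equation as the scaling limit, in the uniform topology and without cutoff. The proofs combine the dissipation hidden in the It\^o--Stratonovich correction, an occupation estimate for the kinetic energy, and $L^q$-estimates that are false without noise.
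\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

This paper is concerned with global classical solutions to the following stochastic nonlinear wave equation on $\Dom=\R^d$ or $\Dom=\T^d=\R^d/\Z^d$, where $d\in\{3,4\}$:
\begin{equation}\label{eq:nlw}
\left\{
\begin{aligned}
\dd u&=v\,\dd t,\\
\dd v-\Delta u\,\dd t&=-|u|^{p-1}u\,\dd t+\sum_{k=1}^K(\sigma_k\cdot\nabla)v\circ\dd W^k_t,\\
(u,v)(0)&=(u_0,v_0).
\end{aligned}\right.
\end{equation}
The unknown $u$ takes values in $\R^n$, so that $n=1$ is the real and $n=2$ the complex case. The power $p\geq3$ is an odd integer and the $W^k$ are independent Brownian motions. The smooth divergence-free fields $\sigma_k$ satisfy $\sum_k\sigma_k\otimes\sigma_k=2\nu\,\mathrm{Id}$, and $\nu>0$ is called the intensity. The noise rearranges the velocity $v=\partial_tu$ by a volume-preserving flow. It therefore leaves unchanged the energy
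\begin{equation}\label{eq:energy}
\mathcal E(u,v)=\int_\Dom\Big(\frac12|v|^2+\frac12|\nabla u|^2+\frac{|u|^{p+1}}{p+1}\Big)\,\dd x.
\end{equation}

Without noise, \eqref{eq:nlw} is the defocusing wave equation. Smooth data give global smooth solutions if $p\leq\frac{d+2}{d-2}$; see \cite{Jor61,Str88,Gri90,SS93}. For larger $p$ the energy is supercritical, and the equation is a standard model for the difficulty met in the 3D Navier--Stokes equations. To the best of our knowledge, global regularity of real solutions in $d=3$ is open for every $p\geq7$. In $d=4$ it is false for complex solutions, by Shao, Wei and Zhang \cite{SWZ25} for $p\geq29$ and by Buckmaster and Chen \cite{BC24} for $p=7$.

It is natural to ask whether a noise that does not remove energy can restore global regularity. Our main result answers this question affirmatively.

\begin{theorem}[Global classical solutions -- Informal version of Theorem \ref{t:global}]\label{t:intro1}
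Let $d\in\{3,4\}$, let $p\geq3$ be odd and let $\nu>0$ be arbitrary. For all smooth initial data in $H^\infty(\Dom)$, equation \eqref{eq:nlw} has a unique solution which is \emph{almost surely global in time} and smooth in space. Its energy is constant in time.
\end{theorem}

The noise is fixed before the data are chosen, and neither is subject to a size condition. One may take $\sigma_k=\sqrt{2\nu}\,e_k$ for $k=1,\dots,d$.

The following heuristic, which is not used in the proofs, explains the result. A wave concentrated at scale $\rho$ interacts with itself for a time $\rho$. The noise carries $v$ away from $u$ in the much shorter time $\rho^2/\nu$. Thus it dominates at small scales, however small $\nu$ is.

In It\^o form, the noise contributes the term $\nu\Delta v$. This term does not appear in the energy balance, but it becomes a true damping when the noise is spread over many modes.

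\begin{theorem}[Scaling limit -- Informal version of Theorem \ref{t:scaling}]\label{t:intro2}
Let $\Dom=\T^d$ and keep $\nu$ fixed. As the weight of each individual mode of the noise tends to zero, $u$ converges in probability, uniformly on $[0,T]\times\T^d$, to the solution of
\begin{equation}\label{eq:damped}
\partial_t^2\widehat u-\nu\Delta\partial_t\widehat u-\Delta\widehat u+|\widehat u|^{p-1}\widehat u=0.
\end{equation}
\end{theorem}

\subsection{Previous works}\label{ss:previous}
For the deterministic supercritical equation, global regularity is known for logarithmically or slightly supercritical nonlinearities \cite{Tao07,CH23}, under an a priori bound on a critical norm \cite{KM11,KV11}, and for special classes of large data \cite{KS17}. Tao \cite{Tao16} constructed defocusing systems in $d=3$ that blow up. For stochastic wave equations with polynomial nonlinearities, see \cite{Chow02} for subcritical growth and \cite{Ond10} for weak solutions. We know of no earlier result giving global smooth solutions for all data and an energy-supercritical power, with an energy-conserving noise.

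For nonlinear Schr\"odinger equations, blow-up is prevented with high probability by a large non-conservative noise \cite{BRZ17,SZZ25}. In the one-dimensional quintic case it is prevented by a white-noise dispersion \cite{DT11}.

Regularization by transport noise goes back to \cite{FGP10}. Galeati \cite{Gal20} found that the It\^o--Stratonovich correction survives as a diffusion in a scaling limit. This was used to delay or suppress blow-up in parabolic equations \cite{FL21,FGL21,A24}, and recently in the 3D Navier--Stokes equations \cite{A26}. We recall that \eqref{eq:damped} also appears as a scaling limit of wave equations with transport noise in a recent preprint of C.~Liu and D.~Luo. We have not been able to check its hypotheses and do not use it. We claim no novelty for the form of the limit equation.

Our starting point is the work of Agresti, Kniely and Tang \cite{AKT26} on reaction--diffusion systems with nonlinearities of arbitrary degree. We take the following idea from them. The correction $\nu\Delta$ defines a dissipative deterministic equation which is globally regular. The stochastic solution inherits this regularity if its deviation from the dissipative dynamics is controlled beyond the energy space, by estimates that do not depend on the shape of the noise. In \cite{AKT26}, as in \cite{FL21,FGL21,A24}, the deviation has to be \emph{small}. For this reason the noise is chosen in terms of the size of the data, and the conclusion holds with high probability.

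\subsection{Novelties}\label{ss:novelties}
Equation \eqref{eq:nlw} has no viscosity, so the parabolic estimates used in \cite{AKT26} are not available. We replace them as follows, and we only need the deviation to be \emph{finite}.

\begin{itemize}
\item \emph{An occupation estimate.} The kinetic energy spends a time of order at most $\rho^2$ in any ball of radius $\rho$, as a Brownian particle would (Proposition \ref{p:occupation}). The proof tests the local energy balance with a weight, in the manner of Morawetz \cite{Mor68}, and obtains moments by Khasminskii's argument \cite{Kha59}. The nonlinearity enters only through its sign.

\item \emph{Stability of the damped dynamics under large rough perturbations.} The $H^2$-estimate for \eqref{eq:damped} holds for all powers by monotonicity; see Kalantarov and Zelik \cite{KZ09}. We show that it persists under the perturbation produced by the noise (Proposition \ref{p:H2}). We use a change of unknown familiar from viscoelasticity \cite{Peg87} and a trace inequality of Fefferman--Phong type \cite{Fef83}.

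\item \emph{$L^q$-estimates without loss of derivatives.} The free wave group is unbounded on $W^{1,q}\times L^q$ for $q\neq2$ \cite{Lit63}. With noise, an exact cancellation in It\^o's formula gives estimates in this space (Proposition \ref{p:Lq}).
\end{itemize}

\subsection{Concrete examples}\label{ss:examples}
Take $\sigma_k=\sqrt{2\nu}\,e_k$, let $W=(W^1,\dots,W^d)$, and consider the septic equation
\[
\dd\,\partial_tu=(\Delta u-|u|^6u)\,\dd t+\sqrt{2\nu}\,\nabla\partial_tu\circ\dd W_t.
\]
For real $u$ on $\R^3$, this is the first odd power not covered by the deterministic theory. For complex $u$ on $\R^4$ and $\nu=0$, there are smooth solutions that blow up \cite{BC24}, and by finite speed of propagation their data can be taken with compact support. By Theorem \ref{t:intro1}, the same data give global smooth solutions almost surely as soon as $\nu>0$.

\subsection{Notation}
We work on a filtered probability space $(\Omega,\F,(\F_t)_{t\geq0},\P)$ satisfying the usual conditions. We write $\|\cdot\|_q$ for the norm of $L^q(\Dom)$, $\langle\cdot,\cdot\rangle$ for the $L^2$-product, and $H^\infty=\bigcap_sH^s(\Dom;\R^n)$. On the torus, $|x-x'|$ is the geodesic distance. We set
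\[
f(u)=|u|^{p-1}u,\qquad F(u)=\frac{|u|^{p+1}}{p+1},\qquad A=1-\Delta,\qquad D\phi=(\phi,\nabla\phi).
\]
The Jacobian $f'(u)$ is symmetric, and
\begin{equation}\label{eq:monotone}
|u|^{p-1}\,\mathrm{Id}\leq f'(u)\leq p\,|u|^{p-1}\,\mathrm{Id}.
\end{equation}
The dependence of the constants in $\lesssim$ is specified at the beginning of Section \ref{s:occupation}.

\section{Preliminaries}

\subsection{Description of the noise}\label{ss:noise}

\begin{definition}[Admissible noise]
A finite family $\sigma=(\sigma_k)_{k=1}^K$ of vector fields on $\Dom$ is \emph{admissible with intensity $\nu>0$} if the $\sigma_k$ are smooth and bounded together with all derivatives, and
\begin{equation}\label{eq:isotropy}
\dv\sigma_k=0,\qquad\sum_k\sigma_k(x)\otimes\sigma_k(x)=2\nu\,\mathrm{Id}\quad\text{for all }x\in\Dom.
\end{equation}
\end{definition}

Besides the constant fields above, this covers the real form of the Fourier noise in \cite{FL21,AKT26}, for any finitely supported, normalized and radially symmetric coefficients $\theta$.

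Let $X_k=\sigma_k\cdot\nabla$. By \eqref{eq:isotropy}, $X_k$ is skew-symmetric, $X_kv=\dv(\sigma_k\otimes v)$, and $\sum_kX_k^2=2\nu\Delta$. Accordingly, \eqref{eq:nlw} is always understood in the It\^o form
\begin{equation}\label{eq:ito}
\dd u=v\,\dd t,\qquad\dd v=\big[\nu\Delta v+\Delta u-f(u)\big]\,\dd t+\sum_kX_kv\,\dd W^k_t.
\end{equation}
On the torus, we measure the weight of individual modes by
\[
\kappa(\sigma)^2=\sup\Big\{\sum_k\Big|\int_{\T^d}\sigma_k\cdot\phi\,\dd x\Big|^2\,:\,\|\phi\|_{L^2(\T^d;\mathbb C^d)}\leq1\Big\}.
\]
For the Fourier noise, Bessel's inequality gives $\kappa(\sigma)^2\leq C_d\,\nu\|\theta\|_{\ell^\infty}^2$.

\subsection{Dyadic decompositions}\label{ss:dyadic}
For $i\geq0$, let $\Cub_i$ be the partition of $\Dom$ into dyadic cubes of side $2^{-i}$, and let $x_Q$ be the center of $Q$. Let $(\Delta_j)_{j\geq0}$ be the inhomogeneous Littlewood--Paley projections. We write $\phi_j=\Delta_j\phi$, $\phi_{\leq J}=\sum_{j\leq J}\phi_j$ and $\phi_{>J}=\phi-\phi_{\leq J}$.

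We use three standard facts. First, $D\Delta_jA^{-1}\dv$ is the convolution with a kernel $K_j$ such that
\begin{equation}\label{eq:kernel}
|K_j(x)|\lesssim2^{jd}(1+2^j|x|)^{-2d-1}.
\end{equation}
The other two are the Bernstein inequalities
\begin{equation}\label{eq:bernstein}
\|\phi_j\|_r\lesssim2^{-j}\|D\phi_j\|_r\quad(1\leq r\leq\infty),\qquad
\|\phi_j\|_\infty\lesssim2^{jd/2}\sup_{Q\in\Cub_j}\|\phi_j\|_{L^2(Q)}.
\end{equation}
For the last one, write $\phi_j$ as its own convolution with a kernel satisfying \eqref{eq:kernel}, and apply the Cauchy--Schwarz inequality on each $Q\in\Cub_j$.

\section{Statement of the main results}

Throughout, $d\in\{3,4\}$, $n\geq1$, $p\geq3$ is odd, and $\sigma$ is admissible with intensity $\nu>0$.

\subsection{Solution concept and local well-posedness}

\begin{definition}[Classical solutions]
Let $u_0,v_0\in H^\infty$. A \emph{local solution} to \eqref{eq:nlw} consists of a stopping time $\tau>0$ and adapted processes $u,v$ on $[0,\tau)$, with paths in $C([0,\tau);H^s)$ for all $s$, which satisfy \eqref{eq:ito} and $(u,v)(0)=(u_0,v_0)$. It is \emph{maximal} if every local solution is a restriction of it, and \emph{global} if $\tau=\infty$ a.s.
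\end{definition}

\begin{proposition}[Local well-posedness]\label{p:lwp}
For all $u_0,v_0\in H^\infty$, there is a unique maximal solution $(u,v,\tau)$. For $\Lambda>\|u_0\|_\infty$, let
\[
\tau_\Lambda=\inf\{t<\tau:\|u(t)\|_\infty\geq\Lambda\},\qquad\inf\emptyset=\infty.
\]
Then $\tau_\Lambda\uparrow\tau$ a.s.\ as $\Lambda\to\infty$, and $\tau_\Lambda<\tau$ a.s.\ on $\{\tau_\Lambda<\infty\}$.
\end{proposition}

The proof is standard and is given in Appendix \ref{app:lwp}.

\begin{lemma}[Local energy balance]\label{l:energy}
Let $e=\frac12|v|^2+\frac12|\nabla u|^2+F(u)$, and let $\psi$ be smooth and bounded together with all derivatives. Then, on $[0,\tau)$,
\begin{equation}\label{eq:local_energy}
\begin{aligned}
\dd\int\psi e\,\dd x
&=\int\Big(\frac\nu2\,\Delta\psi\,|v|^2-\sum_{l=1}^d\partial_l\psi\;\partial_lu\cdot v\Big)\dd x\,\dd t\\
&\quad-\frac12\sum_k\int(X_k\psi)|v|^2\,\dd x\,\dd W^k_t.
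\end{aligned}
\end{equation}
In particular, $\mathcal E(u(t),v(t))=\mathcal E(u_0,v_0)$ a.s.\ for all $t<\tau$.
\end{lemma}

\begin{proof}
By \eqref{eq:isotropy}, $\frac12\sum_k|X_kv|^2=\nu|\nabla v|^2$. Hence It\^o's formula gives
\[
\dd\tfrac12|v|^2=\big[\tfrac\nu2\Delta|v|^2+v\cdot(\Delta u-f(u))\big]\dd t+\tfrac12\sum_kX_k|v|^2\,\dd W^k_t.
\]
Add $\dd\big(\frac12|\nabla u|^2+F(u)\big)=\big(\sum_l\partial_lu\cdot\partial_lv+f(u)\cdot v\big)\dd t$, multiply by $\psi$ and integrate by parts. The choice $\psi=1$ gives the last claim.
\end{proof}

\subsection{Statement of the main results}

\begin{theorem}[Global classical solutions by transport noise]\label{t:global}
For all $u_0,v_0\in H^\infty$, the maximal solution to \eqref{eq:nlw} is global:
\[
\P(\tau=\infty)=1.
\]
Moreover, let $q\in(4,\infty)$ and $T,N\geq1$, and suppose that
\begin{equation}\label{eq:data}
\|u_0\|_{H^2}+\|u_0\|_{W^{1,q}}+\|v_0\|_2+\|v_0\|_q\leq N.
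\end{equation}
Then there is a constant $C$, depending only on $d,n,p,\nu,q,T$ and $N$, such that
\begin{equation}\label{eq:main_bound}
\E\sup_{t\leq T}\Big(\|u(t)\|_{W^{1,q}}^q+\|v(t)\|_q^q\Big)\leq C.
\end{equation}
\end{theorem}

The constant depends on the noise only through $\nu$. This is what allows us to pass to the scaling limit.

\begin{theorem}[Scaling limit without cutoff]\label{t:scaling}
Let $\Dom=\T^d$, $T<\infty$ and $u_0,v_0\in H^\infty$. Let $(\sigma^{a})_{a\geq1}$ be admissible with the same intensity $\nu$, and suppose that $\kappa(\sigma^a)\to0$. Then \eqref{eq:damped} has a unique mild solution $\widehat u\in C([0,T]\times\T^d;\R^n)$ with data $(u_0,v_0)$, and the solutions $u^a$ to \eqref{eq:nlw} satisfy
\[
\lim_{a\to\infty}\P\Big(\sup_{[0,T]\times\T^d}|u^a-\widehat u|\geq\delta\Big)=0\quad\text{for all }\delta>0.
\]
\end{theorem}

The mild formulation is recalled in \eqref{eq:mild} below.

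\begin{remark}[Scope of the results]
Our constants diverge as $\nu\downarrow0$, as they must in the cases where the deterministic solution blows up. Thus we obtain no information on the deterministic problem in $d=3$. We use $d\leq4$ in Corollary \ref{c:Z} and in Section \ref{s:global}, and we make no claim for $d\geq5$. The assumption that $p$ is odd makes $f$ smooth.
\end{remark}

\subsection{Proof strategy}
We write $u=w+Z$, where the stochastic convolution $Z$ collects the martingale part of \eqref{eq:ito}. The remainder $w$ follows a pathwise equation of the same type as \eqref{eq:damped}. The argument has four steps.

\begin{enumerate}
\item The energy balance gives the occupation estimate (Section \ref{s:occupation}).
\item The quadratic variation of $Z$ on a cube is bounded by the occupation functional. Hence $Z$ satisfies Morrey-type bounds that depend only on the energy (Section \ref{s:convolution}).
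\item These bounds and the monotonicity of $f$ give $w\in L^\infty_tH^2$. It follows that $u\in L^\infty_tL^r$ for all $2\leq r<\infty$ (Subsection \ref{ss:H2}).
\item The nonlinearity can now be treated as a given force. The $L^q$-estimates yield $u\in L^\infty_tW^{1,q}$, which excludes blow-up (Subsections \ref{ss:Lq} and \ref{ss:proof_global}).
\end{enumerate}

\section{Occupation estimates for the kinetic energy}\label{s:occupation}

In Sections \ref{s:occupation}--\ref{s:global}, we fix $q,T,N$ as in Theorem \ref{t:global}, data satisfying \eqref{eq:data}, and $\Lambda>\|u_0\|_\infty$. We set
\[
\tb=T\wedge\tau_\Lambda,
\]
so that $\tb<\tau$ a.s. Implicit constants may depend on $d,n,p,\nu,q,T,N$ and on the exponents in the estimate at hand. They \emph{never depend on $\Lambda$, $K$ or $\sigma$}.

By Lemma \ref{l:energy}, the embedding $H^2\hookrightarrow L^{p+1}$ and $\partial_tu=v$, we have
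\begin{equation}\label{eq:energy_bound}
\sup_{t\leq\tb}\Big(\|u(t)\|_{H^1}+\|v(t)\|_2+\int F(u(t))\,\dd x\Big)\lesssim1\quad\text{a.s.}
\end{equation}
For $x_0\in\Dom$ and $\rho\in(0,1]$, define the occupation functional
\[
I_{x_0,\rho}(t)=\int_0^{t\wedge\tb}\int_\Dom\Big(1+\frac{|x-x_0|}\rho\Big)^{-d-1}|v(s,x)|^2\,\dd x\,\dd s.
\]
For $Q\in\Cub_i$, we abbreviate $I_Q=I_{x_Q,2^{-i}}(T)$.

\begin{proposition}[Occupation estimate]\label{p:occupation}
For all $x_0\in\Dom$, $\rho\in(0,1]$ and $t\leq T$,
\begin{equation}\label{eq:conditional}
\E\big[I_{x_0,\rho}(T)-I_{x_0,\rho}(t)\,\big|\,\F_t\big]\lesssim\rho^2\quad\text{a.s.}
\end{equation}
Moreover, for all integers $m\geq1$ and $i\geq0$,
\begin{equation}\label{eq:moments}
\sum_{Q\in\Cub_i}\E I_Q^m\lesssim4^{-i(m-1)}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: Construction of a weight.}
We take $x_0=0$ to simplify the notation. Let
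\[
\lambda=1+\frac{|x|^2}{\rho^2},\qquad g=\lambda^{-1/4},\qquad\omega=\rho^{-2}\lambda^{-5/4}.
\]
Since $d\geq3$, a direct computation on $\R^d$ gives
\begin{align*}
\Delta g&=\rho^{-2}\Big(-\frac d2\lambda^{-5/4}+\frac54(\lambda-1)\lambda^{-9/4}\Big)\leq-\frac\omega4,\\
|\nabla g|^2&=\frac{(\lambda-1)\lambda^{-5/2}}{4\rho^2}\leq\frac\omega4.
\end{align*}
Fix a smooth $\chi$ with $0\leq\chi\leq1$, equal to $1$ on $\{|x|\leq\frac14\}$ and supported in $\{|x|<\frac12\}$. Then $\psi=\chi g$ is a smooth function on $\Dom$. On $\{|x|\geq\frac14\}$, the functions $g$, $\nabla g$, $\Delta g$ and $\omega$ are bounded uniformly in $\rho\leq1$. Hence, with $C$ independent of $\rho$,
\begin{equation}\label{eq:weight}
0\leq\psi\leq1,\qquad\Delta\psi\leq-\frac\omega4+C,\qquad|\nabla\psi|^2\leq\frac\omega4+C\quad\text{on }\Dom.
\end{equation}

\emph{Step 2: Proof of \eqref{eq:conditional}.}
We have $|\nabla\psi||\nabla u||v|\leq\frac\nu4|\nabla\psi|^2|v|^2+\frac1\nu|\nabla u|^2$. By \eqref{eq:energy_bound} and \eqref{eq:weight}, the drift in \eqref{eq:local_energy} is therefore at most
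\[
-\frac\nu{16}\int\omega|v|^2\,\dd x+C.
\]
On $[0,\tb]$, the integrand of the stochastic integral in \eqref{eq:local_energy} is bounded, so this integral is a martingale. Integrate over $[t\wedge\tb,\tb]$, condition on $\F_t$, and use $0\leq\int\psi e\,\dd x\lesssim1$. This yields
\[
\E\Big[\int_{t\wedge\tb}^{\tb}\int\omega|v|^2\,\dd x\,\dd s\,\Big|\,\F_t\Big]\lesssim1.
\]
Since $\rho^2\omega\geq(1+|x|/\rho)^{-d-1}$, we obtain \eqref{eq:conditional}.

\emph{Step 3: Proof of \eqref{eq:moments}.}
Let $Q\in\Cub_i$, and let $\iota\geq0$ be the time derivative of $I_{x_Q,2^{-i}}$. Then
\[
I_Q^m=m!\int_{0<t_1<\dots<t_m<T}\iota(t_1)\cdots\iota(t_m)\,\dd t_1\cdots\dd t_m.
\]
Conditioning successively on $\F_{t_{m-1}},\dots,\F_{t_1}$ and applying \eqref{eq:conditional}, we get
\[
\E I_Q^m\leq m!\,(C4^{-i})^{m-1}\,\E I_Q.
\]
Finally, $\sum_{Q\in\Cub_i}(1+2^i|x-x_Q|)^{-d-1}\lesssim1$. Thus $\sum_{Q\in\Cub_i}I_Q\lesssim1$ by \eqref{eq:energy_bound}.
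\end{proof}

\section{Uniform bounds for the stochastic convolution}\label{s:convolution}

For $t\leq T$, define
\begin{equation}\label{eq:Z}
Z(t)=\frac1\nu\sum_k\int_0^{t\wedge\tb}e^{-(t-s)/\nu}A^{-1}X_kv(s)\,\dd W^k_s.
\end{equation}
The paths of $Z$ are continuous in every $H^s$, and $e^{t/\nu}Z(t)$ is a martingale in $H^1$. Fix
\begin{equation}\label{eq:eps}
\eps=\min\Big\{\frac1{pq},\frac1{8(p+1)^2}\Big\}.
\end{equation}
We measure the size of $Z$ by the random variable
\[
R=1+\sup_{t\leq T}\|Z(t)\|_{H^1}+\sup_{t\leq T}\,\sup_{0\leq i\leq j}\,\sup_{Q\in\Cub_i}2^{i-\eps j}\|DZ_j(t)\|_{L^2(Q)}.
\]

\begin{proposition}[Morrey-type estimate]\label{p:R}
For all $m<\infty$, we have $\E R^m\lesssim1$.
\end{proposition}

\begin{proof}
By \eqref{eq:isotropy} and \eqref{eq:energy_bound}, $\sum_k\|A^{-1}X_kv\|_{H^1}^2\lesssim\|v\|_2^2\lesssim1$ on $[0,\tb]$. The Burkholder--Davis--Gundy (BDG) inequality in Hilbert spaces then bounds all moments of $\sup_t\|Z(t)\|_{H^1}$.

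Next, let $i\leq j$ and $Q\in\Cub_i$. By the Cauchy--Schwarz inequality, \eqref{eq:isotropy} and \eqref{eq:kernel},
\[
\sum_k|D\Delta_jA^{-1}X_kv|^2\lesssim|K_j|*|v|^2.
\]
We also have
\[
\int_Q|K_j(x'-x)|\,\dd x'\lesssim(1+2^i|x-x_Q|)^{-d-1}.
\]
For $|x-x_Q|\leq2^{-i}\sqrt d$, this follows from $\|K_j\|_1\lesssim1$. For the other $x$, the integral is at most the mass of $|K_j|$ outside the ball of radius $|x-x_Q|/2$. That mass is $\lesssim(2^j|x-x_Q|)^{-d-1}$, and $j\geq i$.

Thus the $L^2(Q)$-valued martingale $e^{t/\nu}DZ_j(t)$ has quadratic variation $\lesssim I_Q$ on $[0,T]$. By the BDG inequality and \eqref{eq:moments}, for each integer $m>1/\eps$,
\begin{align*}
\sum_{j\geq0}\sum_{i\leq j}\sum_{Q\in\Cub_i}\E\sup_{t\leq T}\Big(2^{i-\eps j}\|DZ_j(t)\|_{L^2(Q)}\Big)^{2m}
&\lesssim\sum_{j\geq0}\sum_{i\leq j}4^{m(i-\eps j)}\,4^{-i(m-1)}\\
&\lesssim\sum_{j\geq0}4^{(1-m\eps)j}<\infty.\qedhere
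\end{align*}
\end{proof}

We shall use $R$ only through the following pathwise consequences.

\begin{corollary}[Lebesgue and trace estimates]\label{c:Z}
A.s., for all $t\leq T$, $J\geq0$, $r\in[2,1/\eps]$ and $h\in H^1(\Dom;\R)$,
\begin{gather}
\|Z\|_r+\|Z_{\leq J}\|_r\lesssim R,\qquad\|Z_{>J}\|_r\lesssim R\,2^{-J/r},\label{eq:Z_Lr}\\
\|h\,DZ_{\leq J}\|_2\lesssim R\,2^{2\eps J}\|h\|_{H^1}.\label{eq:trace}
\end{gather}
\end{corollary}

\begin{proof}
Since $d\leq4$, the definition of $R$ and \eqref{eq:bernstein} give
\begin{equation}\label{eq:DZ_infty}
\|DZ_j\|_\infty\lesssim2^{jd/2}R\,2^{\eps j-j}\leq R\,2^{\eps j+j}.
\end{equation}
Hence $\|Z_j\|_\infty\lesssim R\,2^{\eps j}$, while $\|Z_j\|_2\lesssim R\,2^{-j}$. Interpolation yields
\[
\|Z_j\|_r\lesssim R\,2^{(\eps-2/r)j}\leq R\,2^{-j/r},
\]
and \eqref{eq:Z_Lr} follows by summation.

For \eqref{eq:trace}, let $M_ih$ be the function whose value on each $Q\in\Cub_i$ is the average of $h$ over $Q$. Poincar\'e's inequality gives $\|h-M_ih\|_2\lesssim2^{-i}\|\nabla h\|_2$. If $g$ is constant on the cubes of $\Cub_i$ and $i\leq j$, then
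\[
\|g\,DZ_j\|_2\leq2^{id/2}\|g\|_2\sup_{Q\in\Cub_i}\|DZ_j\|_{L^2(Q)}\leq R\,2^{\eps j}\,2^i\|g\|_2,
\]
where we used $d\leq4$ again. Now write
\[
h=M_0h+\sum_{i=1}^j(M_ih-M_{i-1}h)+(h-M_jh).
\]
Apply the previous bound to the first $j+1$ terms and \eqref{eq:DZ_infty} to the last one. We obtain $\|h\,DZ_j\|_2\lesssim(j+1)R\,2^{\eps j}\|h\|_{H^1}$. Summing over $j\leq J$ proves \eqref{eq:trace}.
\end{proof}

\section{Global well-posedness -- Proof of Theorem \ref{t:global}}\label{s:global}

\subsection{Pathwise estimates for the damped part}\label{ss:H2}
On $[0,\tb]$, let
\begin{equation}\label{eq:wy}
w=u-Z,\qquad y=w+\frac1\nu A^{-1}v.
\end{equation}
By \eqref{eq:Z}, $\dd(\nu AZ)=-AZ\,\dd t+\sum_kX_kv\,\dd W^k_t$. The stochastic integrals therefore cancel in $\nu Ay=\nu Au-\nu AZ+v$, and \eqref{eq:ito} gives
\begin{align*}
\nu A\partial_ty&=\nu Av+AZ+\nu\Delta v+\Delta u-f(u)\\
&=\nu v+u-Aw-f(u).
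\end{align*}
Since $Aw=Ay-v/\nu$, this reads
\begin{equation}\label{eq:y}
\nu A\partial_ty+Ay+f(u)=u+\Big(\nu+\frac1\nu\Big)v.
\end{equation}
The right-hand side is bounded in $L^2$ by \eqref{eq:energy_bound}.

\begin{proposition}[$H^2$-estimate]\label{p:H2}
A.s., $\sup_{t\leq\tb}\|w(t)\|_{H^2}\lesssim R^{p+1}$. Consequently,
\begin{equation}\label{eq:u_Lr}
\E\sup_{t\leq\tb}\|u(t)\|_r^m\lesssim1\quad\text{for all }r\in[2,pq]\text{ and }m<\infty.
\end{equation}
\end{proposition}

\begin{proof}
Let $Y=\|Ay\|_2$ and $S=R+Y\geq1$. By \eqref{eq:energy_bound} and \eqref{eq:wy}, $\|w\|_{H^2}\lesssim1+Y$. As $d\leq4$, we have $H^2\hookrightarrow L^r$ for all $r\in[2,\infty)$.

\emph{Step 1: A.s., for all $t\leq\tb$,}
\begin{equation}\label{eq:almost_monotone}
\langle f(u),Aw\rangle\geq-CR^{p+1}S.
\end{equation}
Fix $t$ and a sample point. Let $J\geq0$ be the smallest integer with $2^{J/4}\geq S^{p+1}$, so that $2^J\leq2S^{4(p+1)}$. Put $U=w+Z_{\leq J}=u-Z_{>J}$. Then
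\begin{equation}\label{eq:split}
\langle f(u),Aw\rangle=\langle f(U),AU\rangle-\langle f(U),AZ_{\leq J}\rangle+\langle f(u)-f(U),Aw\rangle.
\end{equation}

We begin with the last term. Since $4(p-1)\leq1/\eps$, H\"older's inequality and \eqref{eq:Z_Lr} give
\begin{align*}
|\langle f(u)-f(U),Aw\rangle|
&\lesssim\big(\|u\|_{4(p-1)}+\|U\|_{4(p-1)}\big)^{p-1}\|Z_{>J}\|_4\|Aw\|_2\\
&\lesssim S^{p+1}2^{-J/4}\leq1.
\end{align*}

For the other two terms, let $\mathcal D=\int|U|^{p-1}|DU|^2\,\dd x$. Integrating by parts and using \eqref{eq:monotone}, we find $\langle f(U),AU\rangle\geq\mathcal D$ and
\begin{align*}
|\langle f(U),AZ_{\leq J}\rangle|&\leq p\int|U|^{p-1}|DU||DZ_{\leq J}|\,\dd x\\
&\leq\frac{\mathcal D}2+\frac{p^2}2\int|U|^{p-1}|DZ_{\leq J}|^2\,\dd x.
\end{align*}
Let $h=|U|^{(p+1)/2}$ and $\vartheta=\frac{p-1}{p+1}$. Then $\|h\|_{H^1}^2\lesssim\mathcal D$ and $|U|^{p-1}=h^{2\vartheta}$. By H\"older's inequality, \eqref{eq:trace} and Young's inequality,
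\begin{align*}
\int|U|^{p-1}|DZ_{\leq J}|^2\,\dd x
&\leq\|h\,DZ_{\leq J}\|_2^{2\vartheta}\,\|DZ_{\leq J}\|_2^{2(1-\vartheta)}\\
&\leq CR^2\,2^{4\eps\vartheta J}\,\mathcal D^\vartheta\\
&\leq\frac{\mathcal D}{p^2}+CR^{p+1}2^{2\eps(p-1)J}.
\end{align*}
The choices of $J$ and $\eps$ imply $2^{2\eps(p-1)J}\lesssim S^{8\eps(p^2-1)}\leq S$. Inserting these estimates into \eqref{eq:split}, the terms with $\mathcal D$ cancel and \eqref{eq:almost_monotone} follows.

\emph{Step 2: Conclusion.}
We test \eqref{eq:y} with $Ay=Aw+v/\nu$ and use $\langle f(u),v\rangle=\frac{\dd}{\dd t}\int F(u)\,\dd x$. Together with \eqref{eq:energy_bound} and Step 1, this gives
\begin{align*}
\frac{\dd}{\dd t}\Big(\frac\nu2Y^2+\frac1\nu\int F(u)\,\dd x\Big)+Y^2
&\leq CY+CR^{p+1}(R+Y)\\
&\leq Y^2+CR^{2p+2}.
\end{align*}
By \eqref{eq:data}, $Y(0)+\int F(u_0)\,\dd x\lesssim1$. Hence $Y\lesssim R^{p+1}$ on $[0,\tb]$, which proves the first claim.

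For $r\in[2,pq]$, \eqref{eq:Z_Lr} now gives $\|u\|_r\lesssim\|w\|_{H^2}+\|Z\|_r\lesssim R^{p+1}$. Thus \eqref{eq:u_Lr} follows from Proposition \ref{p:R}.
\end{proof}

\subsection{$L^q$-estimates}\label{ss:Lq}

\begin{proposition}[$W^{1,q}\times L^q$-estimate]\label{p:Lq}
It holds that
\[
\E\sup_{t\leq\tb}\big(\|u(t)\|_{W^{1,q}}^q+\|v(t)\|_q^q\big)\lesssim1.
\]
\end{proposition}

\begin{proof}
Let
\[
\Gamma=1+\sup_{t\leq\tb}\big(\|u\|_q+\|f(u)\|_q+\|f'(u)\|_q\big).
\]
By \eqref{eq:u_Lr}, $\E\Gamma^q\lesssim1$. For $t\leq T$, set
\[
\mathcal U(t)=\E\sup_{s\leq t\wedge\tb}\|\nabla u(s)\|_q^q,\qquad\mathcal V(t)=\E\sup_{s\leq t\wedge\tb}\|v(s)\|_q^q.
\]
We may assume that these quantities are finite. Otherwise, stop also when $\|\nabla u\|_q+\|v\|_q$ reaches a large level, and remove this stopping at the end by monotone convergence.

\emph{Step 1: $\mathcal U(t)\lesssim1+\mathcal V(t)$.}
By \eqref{eq:wy}, $\nabla u=\nabla y-\nu^{-1}\nabla A^{-1}v+\nabla Z$. The operator $\nabla A^{-1}$ is bounded on $L^q$. Applying it to \eqref{eq:y} and solving the resulting linear ODE, we get
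\[
\|\nabla y(t)\|_q\lesssim\Gamma+\int_0^t\|v\|_q\,\dd s\quad\text{for }t\leq\tb.
\]
The operator $\nabla A^{-1}\dv$ is also bounded on $L^q$, and hence on $L^q(\Dom;\ell^2)$ by the Marcinkiewicz--Zygmund theorem. We apply the BDG inequality to $e^{s/\nu}\nabla Z(s,x)$ for each $x$ and integrate in $x$. By \eqref{eq:isotropy},
\begin{align*}
\E\sup_{s\leq t}\|\nabla Z(s)\|_q^q
&\lesssim\E\int_0^{t\wedge\tb}\Big\|\Big(\sum_k|\nabla A^{-1}\dv(\sigma_k\otimes v)|^2\Big)^{1/2}\Big\|_q^q\,\dd s\\
&\lesssim\E\int_0^{t\wedge\tb}\|v\|_q^q\,\dd s.
\end{align*}
This proves Step 1.

\emph{Step 2: A corrected velocity.}
Let
\[
G=u+A^{-1}(f(u)-u),\qquad b=v-\frac G\nu.
\]
Then $\Delta u-f(u)=\Delta G-G$ and $\partial_tG=v+A^{-1}(f'(u)v-v)$. We claim that, on $[0,\tb]$,
\begin{equation}\label{eq:G}
\|G\|_q\lesssim\Gamma,\qquad\|\nabla G\|_q\lesssim\|\nabla u\|_q+\Gamma,\qquad\|\partial_tG\|_q\lesssim\|v\|_q+\Gamma.
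\end{equation}
Only the term $A^{-1}(f'(u)v)$ needs an argument. Define $q_1\in(1,2)$ by $\frac1{q_1}=\frac1q+\frac12$. Since $\frac12\leq\frac2d$, we have $W^{2,q_1}\hookrightarrow L^q$. Therefore
\[
\|A^{-1}(f'(u)v)\|_q\lesssim\|f'(u)\|_q\|v\|_2\lesssim\Gamma.
\]

Substituting $v=b+G/\nu$ in \eqref{eq:ito}, we obtain
\[
\dd b=\Big[\nu\Delta b+2\Delta G-G-\frac{\partial_tG}\nu\Big]\dd t+\sum_kX_k\Big(b+\frac G\nu\Big)\dd W^k_t.
\]
We apply It\^o's formula to $\Phi(b)=|b|^q$ and integrate in $x$. By \eqref{eq:isotropy}, the It\^o correction is
\[
\sum_{l=1}^d\int\Big(\nu\,\Phi''(b)[\partial_lb,\partial_lb]+2\,\Phi''(b)[\partial_lb,\partial_lG]+\frac1\nu\Phi''(b)[\partial_lG,\partial_lG]\Big)\dd x.
\]
After an integration by parts, its first two terms cancel $\int\Phi'(b)\cdot(\nu\Delta b+2\Delta G)\,\dd x$ exactly. Moreover, $\int\Phi'(b)\cdot X_kb\,\dd x=0$. What remains is
\begin{equation}\label{eq:cancellation}
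\begin{aligned}
\dd\|b\|_q^q
&=\int\Big(\frac1\nu\sum_l\Phi''(b)[\partial_lG,\partial_lG]-\Phi'(b)\cdot\Big(G+\frac{\partial_tG}\nu\Big)\Big)\dd x\,\dd t\\
&\quad+\frac1\nu\sum_k\int\Phi'(b)\cdot X_kG\,\dd x\,\dd W^k_t.
\end{aligned}
\end{equation}
This identity contains no derivative of $b$ and no second derivative of $u$.

\emph{Step 3: Conclusion.}
By Young's inequality and \eqref{eq:G}, the drift in \eqref{eq:cancellation} is bounded by $C(\|v\|_q^q+\|\nabla u\|_q^q+\Gamma^q)$. By Minkowski's inequality and \eqref{eq:isotropy}, the quadratic variation of the martingale has density at most $C\|b\|_q^{2q-2}\|\nabla G\|_q^2$. By the BDG and Young inequalities, the expected supremum of this martingale on $[0,t\wedge\tb]$ is at most
\[
\frac12\,\E\sup_{s\leq t\wedge\tb}\|b\|_q^q+C\,\E\int_0^{t\wedge\tb}\big(\|b\|_q^q+\|\nabla G\|_q^q\big)\,\dd s.
\]
We absorb the first term and recall that $\|v-b\|_q\lesssim\Gamma$. It follows that
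\[
\mathcal V(t)\lesssim1+\int_0^t\big(\mathcal U(s)+\mathcal V(s)\big)\,\dd s.
\]
Step 1 and Gr\"onwall's lemma give $\mathcal U(T)+\mathcal V(T)\lesssim1$. Since $\|u\|_q\leq\Gamma$, the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{t:global}}\label{ss:proof_global}

\begin{proof}[Proof of Theorem \ref{t:global}]
Fix $q>4$ and $T\geq1$. Any data in $H^\infty$ satisfy \eqref{eq:data} for some $N$. Since $q>d$, we have $W^{1,q}\hookrightarrow L^\infty$. On $\{\tau_\Lambda\leq T\}$, it holds that $\|u(\tb)\|_\infty=\Lambda$. Hence, by Propositions \ref{p:lwp} and \ref{p:Lq},
\[
\P(\tau\leq T)\leq\P(\tau_\Lambda\leq T)\leq\Lambda^{-q}\,\E\|u(\tb)\|_\infty^q\leq C\Lambda^{-q},
\]
with $C$ independent of $\Lambda$. Letting $\Lambda\to\infty$ and then $T\to\infty$ gives $\tau=\infty$ a.s. The bound \eqref{eq:main_bound} follows from Proposition \ref{p:Lq} by monotone convergence.
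\end{proof}

\section{Scaling limit -- Proof of Theorem \ref{t:scaling}}\label{s:scaling}

For $\lambda\geq0$, let $\pi_\lambda$ solve
\[
\pi_\lambda''+\nu\lambda\pi_\lambda'+\lambda\pi_\lambda=0,\qquad\pi_\lambda(0)=0,\quad\pi_\lambda'(0)=1.
\]
If $\lambda\geq8/\nu^2$, the characteristic roots are negative and differ by at least $\nu\lambda/\sqrt2$. Treating bounded $\lambda$ by continuity, we get
\begin{equation}\label{eq:symbol}
|\pi_\lambda(t)|\lesssim(1+\lambda)^{-1}\quad\text{for }t\leq T.
\end{equation}
Let $P(t)$ be the Fourier multiplier with symbol $\pi_{4\pi^2|\zeta|^2}(t)$, $\zeta\in\Z^d$. Let $u_{\rm lin}$ solve the linear part of \eqref{eq:damped} with data $(u_0,v_0)$. A \emph{mild solution} to \eqref{eq:damped} is a continuous function such that
\begin{equation}\label{eq:mild}
\widehat u(t)=u_{\rm lin}(t)-\int_0^tP(t-s)f(\widehat u(s))\,\dd s.
\end{equation}
By \eqref{eq:symbol} and Gr\"onwall's lemma in $L^2$, there is at most one.

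\begin{proof}[Proof of Theorem \ref{t:scaling}]
\emph{Step 1: The martingale term vanishes.}
Variation of constants in each Fourier mode of \eqref{eq:ito} gives
\begin{equation}\label{eq:mild_stoch}
u^a(t)=u_{\rm lin}(t)-\int_0^tP(t-s)f(u^a(s))\,\dd s+\xi^a(t),
\end{equation}
where
\[
\xi^a(t)=\sum_k\int_0^tP(t-s)\dv(\sigma^a_k\otimes v^a)\,\dd W^k_s.
\]
Let $L\geq1$. For $|\zeta|\leq L$ we use the definition of $\kappa$, and for $|\zeta|>L$ we use Parseval's identity and \eqref{eq:isotropy}. With \eqref{eq:symbol}, this gives
\[
\sum_k\|P(t-s)\dv(\sigma_k^a\otimes v^a)\|_2^2\lesssim\big(\kappa(\sigma^a)^2L^d+L^{-2}\big)\|v^a\|_2^2.
\]
By It\^o's isometry and energy conservation, $\xi^a\to0$ in $L^2(\Omega\times(0,T)\times\T^d)$.

\emph{Step 2: Conclusion.}
Fix $q>4$. For $B\geq1$, let $\mathcal K_B$ be the set of functions $\phi$ such that
\[
\|\phi(t)\|_{W^{1,q}}\leq B,\qquad\|\phi(t)-\phi(s)\|_2\leq B|t-s|\qquad\text{for all }s,t\in[0,T].
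\]
This set is compact in $C([0,T]\times\T^d;\R^n)$. Hence the uniform and the $L^2$-distance are uniformly equivalent on it. By \eqref{eq:main_bound} and energy conservation,
\[
\lim_{B\to\infty}\sup_a\P(u^a\notin\mathcal K_B)=0.
\]
On the event $\{u^a,u^{a'}\in\mathcal K_B\}$, \eqref{eq:mild_stoch} and Gr\"onwall's lemma imply
\[
\|u^a-u^{a'}\|_{L^2((0,T)\times\T^d)}\leq C_B\|\xi^a-\xi^{a'}\|_{L^2((0,T)\times\T^d)}.
\]
By Step 1, $(u^a)$ is therefore Cauchy in probability in $C([0,T]\times\T^d;\R^n)$. Passing to the limit in \eqref{eq:mild_stoch}, we see that its limit solves \eqref{eq:mild} a.s. By uniqueness, the limit is deterministic.
\end{proof}

\appendix
\section{Proof of Proposition \ref{p:lwp}}\label{app:lwp}

Constants in this appendix may depend on $\sigma$. For an integer $s\geq0$, let $\mathcal H^s=H^{s+1}\times H^s$, with squared norm $\sum_{|\alpha|\leq s}\big(\|D\partial^\alpha u\|_2^2+\|\partial^\alpha v\|_2^2\big)$.

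\begin{proof}[Proof of Proposition \ref{p:lwp}]
\emph{Step 1: The linear equation.}
We use the usual commutator argument for degenerate SPDEs; cf.\ \cite{GGK15}. For $|\alpha|\leq s$, the differential operators $C_k=[\partial^\alpha,X_k]$ and $[C_k,X_k]$ have order at most $s$. Since $\partial^\alpha$ commutes with $\sum_kX_k^2=2\nu\Delta$, we have $\sum_k([C_k,X_k]+2X_kC_k)=0$. Hence, for $v\in H^\infty$,
\begin{align*}
\sum_k\|\partial^\alpha X_kv\|_2^2-2\nu\|\nabla\partial^\alpha v\|_2^2
&=\sum_k\big(\langle\partial^\alpha v,[C_k,X_k]v\rangle+\|C_kv\|_2^2\big)\lesssim\|v\|_{H^s}^2,\\
|\langle\partial^\alpha X_kv,\partial^\alpha v\rangle|&=|\langle C_kv,\partial^\alpha v\rangle|\lesssim\|v\|_{H^s}^2.
\end{align*}
Consider \eqref{eq:ito} with $-f(u)$ replaced by a progressively measurable $g\in L^2(\Omega\times(0,T);H^s)$. The two bounds, together with It\^o's formula and the BDG and Gr\"onwall inequalities, give
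\begin{equation}\label{eq:linear}
\E\sup_{t\leq T}\|(u,v)(t)\|_{\mathcal H^s}^2\lesssim\|(u_0,v_0)\|_{\mathcal H^s}^2+\E\int_0^T\|g\|_{H^s}^2\,\dd t.
\end{equation}
This estimate holds uniformly for the approximations obtained by projecting the equation onto a ball in frequency, because the projection only decreases the It\^o term. For smooth data and smooth $g$, a weak limit is a solution with continuous paths in all $\mathcal H^s$. By density, \eqref{eq:linear} then provides a solution with paths in $C([0,T];\mathcal H^s)$ in general. For $s\geq1$, uniqueness follows from the estimate in $\mathcal H^0$.

\emph{Step 2: The nonlinear equation.}
Let $s>d/2$, and let $\chi$ be a Lipschitz function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. As $f$ is a polynomial, the map $u\mapsto\chi(\|u\|_\infty/\Lambda)f(u)$ is Lipschitz on bounded subsets of $H^s$. By Moser's inequality, it has linear growth in $H^s$.

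By \eqref{eq:linear}, the contraction principle and localization, the equation with this nonlinearity has a unique global solution in $\mathcal H^s$. By uniqueness, the solution does not depend on $s$. Let $\tau_\Lambda$ be the first time at which its $L^\infty$-norm reaches $\Lambda$. For $\Lambda'>\Lambda$, the two solutions agree on $[0,\tau_\Lambda]$, and $\tau_\Lambda<\tau_{\Lambda'}$ on $\{\tau_\Lambda<\infty\}$ by continuity. They therefore define a local solution on $[0,\tau)$, where $\tau=\sup_\Lambda\tau_\Lambda$.

Any other local solution agrees with this one up to each $\tau_\Lambda$, as long as it exists. It cannot extend beyond $\tau$, since $\|u\|_\infty$ is unbounded on $[0,\tau)$ when $\tau<\infty$.
\end{proof}

\end{document}
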